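\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[top=1.5in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue,linktocpage=true]{hyperref}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\too}{\longrightarrow}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
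\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\oU}{\overline{U}}
\newcommand{\DD}{\mathbb{D}\partial}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\title{Whittaker reduction and the boundary of tame and wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dual boundary complex of a $GL_n$-character variety of a punctured sphere, with generic semisimple monodromy of arbitrary multiplicities, has the homotopy type of a sphere. The same holds for smooth wild character varieties in every genus, and for generic multiplicative quiver varieties. This proves the weak geometric $P=W$ conjecture for $GL_n$. The proof decomposes these varieties by repeated reduction along Bruhat-type slices.
\end{abstract}

\maketitle
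\tableofcontents

\section*{Introduction}
A smooth complex variety $X$ can be compactified by adding a divisor with simple normal crossings. The intersections of the components of this divisor are recorded by the dual boundary complex $\DD X$, whose homotopy type depends only on $X$ \cite{pay}.

Suppose that $X$ is a smooth Betti moduli space of dimension $d$, parametrizing local systems on a punctured curve with prescribed behavior at the punctures. The geometric $P=W$ conjecture of Katzarkov, Noll, Pandit, and Simpson \cite{knps,sim} identifies $\DD X$ with the sphere at infinity in the base of the corresponding Hitchin fibration. Its weak form is the assertion that
\[\DD X\simeq S^{d-1}.\]
The basic example comes from the projective line, where $X$ is the variety
\[\left\{(x_1,\ldots,x_r)\in C_1\times\cdots\times C_r\mid x_1\cdots x_r=1\right\}/PGL_n\]
attached to a generic tuple of semisimple conjugacy classes in $GL_n$.

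\subsection*{Boundaries of character varieties}
The first cases of the weak conjecture are due to Komyo \cite{kom}, and Simpson \cite{sim} proved it on punctured spheres in rank two. Mauri, Mazzon, and Stevenson \cite{mms} treated closed curves of genus one, and Huang and Su \cite{hs} recently studied the full conjecture in rank two. When only the characteristic polynomials of the monodromies are fixed, related compactifications have been constructed in \cite{ff,kim,su3}.

For punctured curves in arbitrary rank, the strongest result we know is that of Su \cite[Theorem 3.10]{su2}, which builds on the cell decomposition of Mellit \cite{mel}. It applies to ``very generic'' tuples, in which one of the classes has $n$ distinct eigenvalues. In the presence of irregular singularities, the conjecture is known for the Painlev\'e spaces \cite{ns} and for a class of spaces on $\mathbb{P}^1$ with a single irregular point \cite[Theorem 4.7]{su1}. The decompositions in \cite{mel,su1,su2} measure all positions against a complete flag supplied by one of the punctures. When every puncture has a repeated eigenvalue there is no such flag.

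\subsection*{Reduction along slices}
Generalizing the cross-section of Steinberg \cite{ste}, He and Lusztig \cite{hl} and Sevostyanov \cite{sev} attached to suitable Weyl group elements $w$ the subvarieties
\[\Sigma=U_wZw\qquad\text{and}\qquad\Omega=UZwU\]
of a reductive group, where $U$ is unipotent and $Z$ is a smaller reductive group. B\u{a}libanu \cite{bal} used them to define a Whittaker reduction for group-valued moment maps $\mu$, which can be computed on either side of the isomorphism
\[\mu^{-1}(\Sigma)\cong\mu^{-1}(\Omega)/U.\]
Thus restricting a group-valued map to a Bruhat-type cell allows one to split off the unipotent symmetries, and what remains has a smaller reductive structure group.

We use this isomorphism from \cite{bal} in Section \ref{third}. A Betti space is a reduction along a product of cells $UwU$, and we show that a similar procedure can be iterated. Whenever two partial flags can be compared, we stratify by their relative position and reduce along the corresponding cell. No complete flag is needed, and the iteration ends at the twisted character varieties
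\[Y_{g,k}=\Big\{(a_i,b_i)\in GL_k^{2g}\ \Big|\ \prod[a_i,b_i]=\zeta\Big\}/PGL_k\]
of closed surfaces, where $\zeta$ is a primitive $k$-th root of unity. These are in turn analyzed by a Whittaker reduction, along the slice of the longest element. In place of Poisson brackets, we keep track of dimensions and volume forms.

\subsection*{Summary of results}
Our main result is Theorem \ref{main}.

\begin{theorem*}
Let $X$ be a connected component of a smooth Betti space for $GL_n$, tame or wild and of any genus, or of a generic multiplicative quiver variety. If $\dim X=d$, then $\DD X$ is homotopy equivalent to $S^{d-1}$.
\end{theorem*}

Smooth Betti spaces are introduced in Definition \ref{betti}. They include the character varieties of punctured spheres for all generic semisimple classes, and they allow any number of irregular points, ramified or not. The theorem follows from a decomposition that we prove in Corollary \ref{weight} and Lemma \ref{pieces}.

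\begin{theorem*}
The integral motive with compact supports $M^c(X)$ is an iterated extension of motives
\[M^c(Y_{g,k})(b)[2b]\qquad\text{with}\qquad b\geq0\quad\text{and}\quad\dim Y_{g,k}+2b=d.\]
Exactly one of these has $b=0$, and $X$ is stably birational to the corresponding variety $Y_{g,k}$.
\end{theorem*}

Here $g$ and $k$ vary from piece to piece, and $g$ is usually positive even when the original curve is $\mathbb{P}^1$. We do not address the compatibility with the Hitchin map, or groups other than $GL_n$.

Several other ingredients have precedents. Our iteration resembles the reduction algorithms for matrix problems \cite{dro} and for quiver moduli \cite{sch}, and Lemma \ref{square} is a block version of the basic step of \cite{deo,mel}. The use of motives to discard affine factors is due to Su \cite{su2}. The torus charts of Section \ref{third} are variants of the coordinates of Fock and Goncharov \cite{fg}, and cutting along a curve follows \cite{sim}. The computation of a dual complex as a finite quotient of a skeleton comes from \cite{mms}.

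\subsection*{Structure of the paper}
Section \ref{first} fixes our conventions on slices, Betti spaces, and motives. In Section \ref{second} we set up the iterated reduction and prove that it terminates. Section \ref{third} determines the boundary complexes of the varieties at which it ends, and Section \ref{fourth} assembles the proof of the main theorem.

\section{Review of slices and Betti spaces}
\label{first}
All varieties are complex and reduced, but possibly reducible. We describe the slices in block form in Section \ref{1.1}, use them to present Betti spaces in Section \ref{1.2}, and recall the link between motives and boundary complexes in Section \ref{1.3}.

\subsection{Slices in block form}
\label{1.1}
Fix a finite set of \emph{labels} $i$, vector spaces $V_i$ of dimension $n_i>0$, and let $H=\prod GL(V_i)$. We write $\Gm\subset H$ for the diagonal group of scalars. A \emph{word} $\bi=(i_1,\ldots,i_l)$, in which labels may repeat, determines an $H$-module
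\[V_\bi=V_{i_1}\oplus\cdots\oplus V_{i_l}\]
with its standard partial flag. Let $U_\bi$ and $\oU_\bi$ be the groups of block upper and block lower unitriangular matrices.

A \emph{monomial map} $w:V_\bi\too V_\bj$ permutes the summands, respecting labels, and multiplies each by a nonzero scalar. Its cell and its slice are
\[\Omega_w\coloneqq U_\bj wU_\bi\qquad\text{and}\qquad\Sigma_w\coloneqq(U_\bj\cap w\oU_\bi w^{-1})w.\]
Write $u(w)=\dim U_\bi=\dim U_\bj$ and $\ell(w)=\dim\Sigma_w$. The latter is the sum of $n_in_j$ over the pairs of summands whose order is reversed by $w$. By the Bruhat decomposition, multiplication gives $H$-equivariant isomorphisms
\begin{equation}
\label{slice}
\Sigma_w\times U_\bi\cong\Omega_w,\qquad\text{and}\qquad\Sigma_v\times\Sigma_w\cong\Sigma_{vw}\quad\text{if }\ell(vw)=\ell(v)+\ell(w).
\end{equation}
Through the exponential map, each of these $H$-varieties is isomorphic to a representation of $H/\Gm$.

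\subsection{Betti spaces}
\label{1.2}
Consider a curve of genus $g$ with $r\geq1$ punctures, and let $V_0=\CC^n$. A \emph{boundary condition} at the $j$-th puncture is a nonempty sequence of monomial maps $w_{j1},\ldots,w_{jm_j}$ whose product is an automorphism of an $n$-dimensional space $V_{\bi_j}$. These maps form a closed braid, and we give each closed strand its own label. Let $R$ be the variety of solutions of
\begin{equation}
\label{relation}
\prod_{i=1}^g[a_i,b_i]\prod_{j=1}^rc_j^{-1}\omega_{j1}\cdots\omega_{jm_j}c_j=1,
\end{equation}
where $a_i,b_i\in GL(V_0)$, the $c_j:V_0\too V_{\bi_j}$ are isomorphisms, and $\omega_{jl}\in\Omega_{w_{jl}}$.

Let $\cU$ be the product of the groups $U_\bi$ attached to the sources of all the $w_{jl}$. It acts on $R$ by inserting $u^{-1}u$ between cyclically consecutive factors $\omega_{jl}$, with $U_{\bi_j}$ also acting by $c_j\mapsto uc_j$. The quotient stack of $R$ by $H\ltimes\cU$ classifies local systems equipped with a cycle of partial flags around each puncture, in the relative positions $w_{jl}$, whose graded pieces have prescribed scalar monodromy.

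\begin{definition}
\label{betti}
A \emph{smooth Betti space} is a smooth affine variety $X$, of pure dimension
\[d=2+(2g-2+r)n^2+\sum_{j,l}\ell(w_{jl})-\sum_{i\neq0}n_i^2,\]
over which some such $R$ is a principal $(H\ltimes\cU)/\Gm$-bundle.
\end{definition}

\begin{example}
Take $m_j=1$ and let $w_{j1}$ be block diagonal with distinct scalars. A matrix which acts on the graded pieces of a flag by these scalars is semisimple, and it determines the flag. We obtain the tame character variety with semisimple classes $C_j\ni w_{j1}$. When the classes are generic, it is a smooth Betti space \cite[Theorem 2.1.5]{hlrv}.
\end{example}

\begin{example}
The Stokes filtrations at an irregular point form a cycle of partial flags whose relative positions are block permutations \cite{boa2}. If the formal monodromies are semisimple, refining these flags by their eigenspaces gives a boundary condition in our sense. The resulting wild character variety is a quasi-Hamiltonian reduction of a smooth affine variety by a reductive group \cite{boa1,by}. For generic eigenvalues this group acts freely modulo scalars, and we again obtain a smooth Betti space.
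\end{example}

\begin{example}
\label{closedex}
A single puncture with scalar monodromy gives the variety $Y_{g,k}$ of the introduction, where we suppress $\zeta$ from the notation and require $k=1$ if $g=0$. We use the following facts from \cite[Sections 2.2 and 3.5]{hrv}. The product of commutators $GL_k^{2g}\too SL_k$ is a submersion along the fiber over $\zeta$, and $PGL_k$ acts freely on this fiber. The quotient $Y_{g,k}$ is connected of dimension $(2g-2)k^2+2$, and it is a torus if $g\leq1$ or $k=1$.
\end{example}

A closely related family consists of the multiplicative quiver varieties of Crawley-Boevey and Shaw \cite{cbs}. Given a quiver on the set of labels and scalars $q_i\in\CC^*$, one takes maps $a:V_i\too V_j$ and $a^*:V_j\too V_i$ for each arrow, with $1+aa^*$ invertible. At each vertex $i$, the product in a fixed order of the factors $1+aa^*$ for incoming arrows and $(1+a^*a)^{-1}$ for outgoing arrows is required to be $q_i$. We call the quotient by $H$ \emph{generic} if all solutions are simple modules. It is then smooth and affine, of pure dimension
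\begin{equation}
\label{quiverdim}
2+2\sum_{i\to j}n_in_j-2\sum_in_i^2.
\end{equation}

\subsection{Motives and boundary complexes}
\label{1.3}
By an \emph{affine bundle} we mean a torsor under a vector bundle. Every variety $Z$ has a motive with compact supports $M^c(Z)$ in Voevodsky's category of geometric motives over $\CC$ with integer coefficients. We need three of its properties \cite[Section 4]{voe}.
\begin{enumerate}[label=(M\arabic*),topsep=2.5pt,itemsep=2.5pt]
\item If $Z'\subset Z$ is closed, there is a distinguished triangle $M^c(Z')\to M^c(Z)\to M^c(Z\setminus Z')\to$.
\item If $E\too Z$ is an affine bundle of rank $b$, then $M^c(E)\cong M^c(Z)(b)[2b]$.
\item If $Z$ is smooth, connected, and quasi-projective, then
\[\Hom\big(M^c(Z)(b)[2b],\ZZ[p]\big)=\begin{cases}\widetilde H^{p-1}(\DD Z,\ZZ)&\text{if }b=0,\\0&\text{if }b>0.\end{cases}\]
\end{enumerate}
For projective $Z$, the last property is the computation of motivic cohomology in weights $\leq0$, with the convention $S^{-1}=\emptyset$. It follows in general by resolving $M^c(Z)$ by the closed strata of a normal crossing compactification.

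\begin{remark}
\label{tower}
Suppose that $P\too Z$ is a principal bundle for a group $L\ltimes N$ with $N$ unipotent. Filtering $N$ by its lower central series writes $P/L\too Z$ as a tower of affine bundles of total rank $\dim N$.
\end{remark}

\section{Iterated reduction}
\label{second}
In Section \ref{2.1} we enlarge the class of equations \eqref{relation} to one which is stable under reduction along cells. The individual steps of the reduction are given in Section \ref{2.2}, and in Section \ref{2.3} we show that they lead to closed surfaces.

\subsection{Systems}
\label{2.1}
Fix labels as in Section \ref{1.1}, and finitely many \emph{variables} $x$, each ranging over all isomorphisms $V_\bi\too V_\bj$ between two given words. A variable is \emph{plain} if both words have length one. We consider two kinds of letters.
\begin{itemize}[topsep=2.5pt,itemsep=2.5pt]
\item An \emph{edge letter} is a direct sum of identity maps, variables, and inverses of variables.
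\item A \emph{cell letter} is an unknown which ranges over a given cell $\Omega_w$ and is used only once. It is \emph{trivial} if $w=1$.
\end{itemize}
An \emph{equation} sets a cyclically composable product of letters equal to $1$. We require that every edge letter have a cell letter on each side, in the cyclic order.

Between any two consecutive letters of an equation there is a word, whose entries we call \emph{slots}. Suppose we are given finitely many equations in which every $x$ and every $x^{-1}$ occurs exactly once altogether. Each slot is an input of some letter, and we define its successor as follows. If it enters a cell letter, it follows the permutation $w$. If it enters an identity summand, it passes straight through. If it is the $p$-th input of $x^{\pm1}$, it jumps to the $p$-th output of $x^{\mp1}$. This is a label-preserving permutation of the slots, and we call its cycles \emph{circuits}.

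\begin{definition}
Such a collection of equations is a \emph{system} $\cD$ if, for each label, the slots with that label form exactly one circuit. Its \emph{weight} is
\[\nu(\cD)\coloneqq2+\sum_{\text{variables}}(\text{size})^2-\sum_{\text{equations}}(\text{size})^2-\sum_{\text{labels}}n_i^2+\sum_{\text{cell letters}}\big(2u(w)+\ell(w)\big),\]
where the size is the dimension of the space on which a variable or an equation acts.
\end{definition}

The solutions of $\cD$ form an affine $H$-variety $R(\cD)$. We say that $\cD$ is \emph{free} if $H/\Gm$ acts freely on it. In this case $R(\cD)$ is a principal bundle over the affine quotient $X(\cD)$, by Luna's slice theorem.

\begin{definition}
\label{classes}
Let $(\cC_\nu)_{\nu\in\ZZ}$ be the smallest family of classes of varieties, closed under isomorphism, with the following properties.
\begin{itemize}[topsep=2.5pt,itemsep=2.5pt]
\item $\cC_\nu$ contains the empty set and every $Y_{g,k}$ of dimension $\nu$.
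\item If $Z'\subset Z$ is closed and both $Z'$ and $Z\setminus Z'$ are in $\cC_\nu$, then so is $Z$.
\item If $E\too Z$ is an affine bundle of rank $b$, then $Z\in\cC_\nu$ if and only if $E\in\cC_{\nu+2b}$.
\end{itemize}
\end{definition}

We will show that $X(\cD)\in\cC_{\nu(\cD)}$ for every free system $\cD$. Say that a locally closed subset $Z\subset X(\cD)$ is \emph{equivalent} to a free system $\cD'$ if one can pass from $Z$ to $X(\cD')$ through a zigzag of affine bundles whose ranks add up to
\[\tfrac12\big(\nu(\cD')-\nu(\cD)\big).\]
Here a rank counts positively when we move from a base to a total space, and negatively otherwise. Then $Z\in\cC_{\nu(\cD)}$ if and only if $X(\cD')\in\cC_{\nu(\cD')}$. When $Z=X(\cD)$ we say that the two systems are equivalent.

We will repeatedly use the following observation. If $R'\cong R\times E$ equivariantly, for a representation $E$ of $H/\Gm$, then the action on $R'$ is free if and only if the action on $R$ is, and one quotient is a vector bundle over the other. Factors written $\Aff^b$ below are always representations of this kind.

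The \emph{complexity} of a system is the triple consisting of
\begin{enumerate}[label=(\roman*),topsep=2.5pt,itemsep=2.5pt]
\item the multiset of the dimensions $n_i$,
\item the number of variables that are not plain, and
\item the sum of $\ell(w)$ over all cell letters.
\end{enumerate}
Triples are ordered lexicographically, and two multisets are compared at the largest integer whose multiplicities in them differ. This is a well-ordering.

\subsection{The reduction steps}
\label{2.2}
Throughout this section $\cD$ is a free system.

\begin{lemma}
\label{merge}
Suppose that $\ell(vw)=\ell(v)+\ell(w)$. Replacing adjacent cell letters of types $v$ and $w$ by one of type $vw$, or conversely, gives an equivalent system of the same complexity.
\end{lemma}
\begin{proof}
By \eqref{slice}, multiplication $\Omega_v\times\Omega_w\too\Omega_{vw}$ is equivariantly a product with $\Aff^{u(w)}$. The two weights differ by $2u(w)$.
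\end{proof}

\begin{lemma}
\label{contract}
Let $x:V_i\too V_\bj$ be a variable or the inverse of one, and suppose that the label $i$ does not occur in $\bj$. Then $\cD$ is equivalent to the system $\cD'$ obtained by substituting the word $\bj$ for $i$ everywhere and replacing $x^{\pm1}$ by identity maps.
\end{lemma}

We call this \emph{contracting} $x$. It removes the label $i$ and keeps all the others.

\begin{proof}
Cut at $x$, the circuit of $i$ is a path from the output of $x^{-1}$ to the input of $x$. In $\cD'$ this path becomes a cable of parallel strands. A circuit that used to jump from the $q$-th input of $x^{-1}$ to the $q$-th output of $x$ now runs along the $q$-th strand of the cable, so $\cD'$ is a system.

The group $GL(V_i)$ acts simply transitively on the values of $x$. Therefore $X(\cD)=R_1/H'$, where $R_1$ is the locus on which $x$ is a fixed identification $V_i=V_\bj$ and $H'$ is the group of $\cD'$. Let $N=U_\bj$, and suppose that the cable passes $m$ times through cell letters. Substituting $\bj$ for $i$ enlarges a cell $UwU$ to
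\[U(N\times\cdots\times N)wU,\]
with one factor for each passage, and the components in these factors are uniquely determined. We get a map $R(\cD')\too N^m$ whose fiber over the identity is $R_1$.

For $1\leq l\leq m$, let $h\in N$ act on the portion of the cable which follows the $l$-th passage, in the following way. Multiply the cell letter where this portion begins by $h$ on the left, and the cell letter where it ends by $h^{-1}$ on the right, in the appropriate blocks. If the portion jumps from an input of $y^{\pm1}$ to an output of $y^{\mp1}$, also replace $y^{\pm1}$ by $y^{\pm1}h^{-1}$. This preserves all the equations, and defines an action of $N^m$ on $R(\cD')$ normalized by $H'$.

The $l$-th factor multiplies the $l$-th component by $h$ on the left, and the next one by $h^{-1}$ on the right. For $l=m$ the portion ends at a cell letter whose source already contained $\bj$ in $\cD$, so $h^{-1}$ is absorbed there without changing any component. Hence $N^m$ acts simply transitively on the components, and $R(\cD')\cong N^m\times R_1$. Finally, the contributions of $x$ and $i$ to the weight cancel and the numbers $\ell(w)$ do not change, so $\nu(\cD')-\nu(\cD)=2m\dim N$.
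\end{proof}

Now let $x:V_\bi\too V_\bj$ be any variable. The relative position of the two standard flags under $x$ is a matrix $\sm=(m_{pq})$ of nonnegative integers, with row sums $n_{i_p}$ and column sums $n_{j_q}$. These matrices index the double cosets of the two parabolic subgroups, so they stratify $X(\cD)$ by locally closed subsets $X_\sm$.

\begin{proposition}
\label{bruhat}
If some row or column of $\sm$ has at least two nonzero entries, then $X_\sm$ is equivalent to a system with a smaller multiset of dimensions. Otherwise it is equivalent to a system with the same labels and variables, except that $x$ is replaced by plain variables.
\end{proposition}
\begin{proof}
For each $m_{pq}\neq0$ introduce a new label $(p,q)$ of dimension $m_{pq}$. Let $\bi'$ list these labels ordered first by $p$ and then by $q$, let $\bj'$ list them ordered first by $q$ and then by $p$, and let $w:V_{\bi'}\too V_{\bj'}$ be the permutation. Define $\alpha,\beta,\gamma,\delta$ to be the sums of $m_{pq}m_{p'q'}$ over the respective ranges
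\[(p<p',\,q<q'),\qquad(p<p',\,q>q'),\qquad(p<p',\,q=q'),\qquad(p=p',\,q<q').\]
Then $\dim U_\bi=\alpha+\beta+\gamma$, $\dim U_\bj=\alpha+\beta+\delta$, and $\ell(w)=\beta$. The automorphisms of $V_{\bi'}$ that preserve both the filtration by $p$ and the filtration by $q$ form a group $Z\ltimes N$, where $Z=\prod GL_{m_{pq}}$ and $N$ is unipotent of dimension $\alpha+\gamma+\delta$.

Every $x$ in position $\sm$ can be factored as
\[x=u'zwyu,\qquad u\in U_\bi,\quad u'\in U_\bj,\]
where $y=\bigoplus y_p$ and $z=\bigoplus z_q$ are sums of isomorphisms
\[y_p:V_{i_p}\too\bigoplus_qV_{(p,q)}\qquad\text{and}\qquad z_q:\bigoplus_pV_{(p,q)}\too V_{j_q}.\]
The factorizations of a given $x$ form a torsor under $Z\ltimes N$. Let $\widetilde R$ be the variety of solutions of $\cD$ together with a factorization of $x$, and let $H'=H\times Z$. Then $H'/\Gm$ acts freely on $\widetilde R$, and by Remark \ref{tower} the map $\widetilde R/H'\too X_\sm$ is a tower of affine bundles of total rank $\dim N$. Absorbing $u$ and $u'$ into the cell letters next to $x$ and $x^{-1}$ gives
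\[\widetilde R\cong R^\sharp\times U_\bi\times U_\bj,\]
where $R^\sharp$ is the variety of solutions of the equations in which $x$ is replaced by $zwy$.

To obtain a system $\cD'$ with the new variables $y_p$ and $z_q$, replace the edge letter $A\oplus x\oplus B$ by
\[(1\oplus z\oplus1)\,\omega\,(A\oplus y\oplus B),\qquad\omega\in\Omega_{1\oplus w\oplus1},\]
and then treat $x^{-1}=y^{-1}w^{-1}z^{-1}$ in the same way. The old circuits now jump along $y_p$ and $z_q$ instead of $x$. The slots labeled $(p,q)$ form one circuit, which runs from $y_p$ to $z_q$ and back from $z_q^{-1}$ to $y_p^{-1}$.

The new cell letter has a unique factorization
\[\omega=v'(1\oplus wv\oplus1),\]
where $v'$ is unitriangular for the coarser flag in which labels with equal $q$ are merged, and $v$ is unitriangular and supported on the pairs with $p<p'$ and $q\geq q'$. Moving $v'$ across $z$ and $v$ across $y$, we can absorb both into the neighboring cell letters. We do this for the two new cell letters, in the reverse of the order in which they were created. If $u_1$ and $u_2$ are their values of $u(\cdot)$, we obtain
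\[R(\cD')\cong R^\sharp\times\Aff^{u_1+\beta}\times\Aff^{u_2+\beta}.\]
So $\cD'$ is free, and the ranks in the zigzag from $X_\sm$ to $X(\cD')$ add up to
\[(\alpha+\gamma+\delta)-(2\alpha+2\beta+\gamma+\delta)+(u_1+u_2+2\beta)=u_1+u_2-\alpha.\]
On the other hand, the squared size of $x$ is $\dim Z+2(\alpha+\beta+\gamma+\delta)$. The squared sizes of the $y_p$ add up to $\dim Z+2\delta$, and those of the $z_q$ to $\dim Z+2\gamma$. The new labels contribute $-\dim Z$ to the weight, and the new cell letters contribute $2(u_1+u_2+\beta)$. Therefore
\[\nu(\cD')-\nu(\cD)=2(u_1+u_2-\alpha),\]
and $X_\sm$ is equivalent to $\cD'$.

It remains to apply Lemma \ref{contract}. For every row $p$ with a single nonzero entry, contract $y_p^{-1}$, removing the new label in that row. If there are other rows, choose one for which $n_{i_p}$ is largest and contract $y_p$. This removes a label whose dimension exceeds that of every remaining new label, so the multiset has decreased. If there are no other rows, then no new labels remain. In that case either some column $q$ has two nonzero entries, and contracting $z_q^{-1}$ removes the label $j_q$, or else all the $z_q$ are plain.
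\end{proof}

\begin{lemma}
\label{square}
Suppose that all variables are plain, and that some equation contains adjacent cell letters $\omega_1\in\Omega_{s^{-1}}$ and $\omega_2\in\Omega_s$, where the permutation $s$ exchanges two neighboring summands $V_i$ and $V_j$. Then $X(\cD)$ has a finite stratification by subsets equivalent to systems of smaller complexity.
\end{lemma}
\begin{proof}
Let $c=n_in_j$ and $u=u(s)$, and write $E(\cdot)$ and $F(\cdot)$ for the upper and lower unitriangular matrices on $V_i\oplus V_j$. By \eqref{slice} and its mirror image, the pair $(\omega_1,\omega_2)$ amounts to a point of $\Aff^c$ which does not enter the equations, together with a triple $(v_1,\phi,v_2)$ such that
\[\omega_1\omega_2=v_1F(\phi)v_2.\]
Here $v_1$ and $v_2$ are trivial cell letters and $\phi\in\Hom(V_i,V_j)$. The pair contributes $4u+2c$ to the weight. We stratify by the rank $\rho$ of $\phi$.

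If $\rho=0$, replace $\omega_1\omega_2$ by $v_1v_2$. This removes a factor $\Aff^c$ and lowers the weight by $2c$.

If $\phi$ is invertible, then
\[F(\phi)=E(\phi^{-1})\,s'\,(\phi\oplus\phi^{-1})\,E(\phi^{-1}),\qquad s'=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
Regard $\phi$ as a new plain variable, and replace $\omega_1\omega_2$ by $\omega(\phi\oplus\phi^{-1})v_2$ with $\omega\in\Omega_{s'}$. The letter $\omega$ is uniquely a product $v_1s'v$, where $v$ is unitriangular on $V_j\oplus V_i$, and $v$ can be absorbed into $v_2$. So the variety of solutions of the new system is isomorphic to the locus in $R(\cD)$ where $\phi$ is invertible. The new cell letters contribute $4u+c$ to the weight and $\phi$ contributes $c$, so the weight is unchanged.

In both cases a circuit leaves the modified part of the equation in the position in which it entered, as it did before. So we obtain a system, and the third component of the complexity has decreased while the first two are unchanged.

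For the remaining ranks, introduce a variable $x\in GL(V_i\oplus V_j)$, replace $\omega_1\omega_2$ by $v_1xv_2$, and add the equation
\[x^{-1}\omega_1'\omega_2'=1\]
on $V_i\oplus V_j$, where $\omega_1'$ and $\omega_2'$ are cell letters exchanging the two summands. The circuits through $x$ make a detour through the new equation, so this is a system. Its variety of solutions is $R(\cD)\times\Aff^{2c}$ and its weight is $\nu(\cD)+4c$. It is therefore equivalent to $\cD$, compatibly with the rank of $\phi$. The relative position of $x=E(\cdot)F(\phi)E(\cdot)$ is
\[\begin{pmatrix}n_i-\rho&\rho\\\rho&n_j-\rho\end{pmatrix}.\]
When $\phi$ is neither zero nor invertible, one of the rows has two nonzero entries, and Proposition \ref{bruhat} applies.
\end{proof}

\subsection{The decomposition}
\label{2.3}
We can now run the reduction to its end.

\begin{theorem}
\label{decomposition}
If $\cD$ is a free system, then $X(\cD)\in\cC_{\nu(\cD)}$.
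\end{theorem}
\begin{proof}
We induct on complexity. By Proposition \ref{bruhat} we may assume that all variables are plain, so that all edge letters are block diagonal.

Suppose that some equation contains a cell letter with $\ell(w)>0$. By Lemma \ref{merge} we can write each cell letter of this equation as a product of one of diagonal type and several whose types are simple transpositions. A transposition letter can be moved across a diagonal cell letter by Lemma \ref{merge}. It can be moved across an edge letter $A$ by the change of variables $\omega A=A'\omega'$, where $A'$ is $A$ with its summands permuted. This only slides variables along strands, so it preserves the circuit condition, the weight, and the complexity.

We may thus assume that the transpositions are consecutive, and form a word in a symmetric group. If this word is reduced, they merge into a single cell $\Omega_w$ with $\ell(w)>0$. No element of this cell matches the standard flags, while all the other letters do, so $X(\cD)$ is empty. If the word is not reduced, braid relations transform it into one with two equal adjacent letters. These relations are instances of Lemma \ref{merge}, and we conclude by Lemma \ref{square}.

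Finally, suppose that $\ell(w)=0$ for all cell letters. Consider an equation on $V_\bi$ with $m$ cell letters. It amounts to one equation for each diagonal block, together with a formula for the unipotent part of one cell letter. Replacing it by its diagonal blocks removes a factor $U_\bi^{m-1}$ and lowers the weight by $2(m-1)\dim U_\bi$. So we may assume that all words have length one.

Each equation now sets a product of variables equal to a scalar. View it as a polygon, or as a sphere with one vertex if it has no variables, and glue the side $x$ to the side $x^{-1}$. The result is a closed oriented surface whose vertices are the circuits, and therefore the labels. On a component of genus $g$ all labels have the same dimension $k$, and this component contributes $(2g-2)k^2$ to the weight. Bringing it to normal form leaves one group $GL_k$ and one equation $\prod[a_i,b_i]=\zeta$, for a scalar $\zeta$.

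Assume that there is a solution, so that $\zeta^k=1$. Since $\cD$ is free, the surface is connected, and $k=1$ if $g=0$. Moreover $\zeta$ is primitive, since otherwise a direct sum of smaller solutions would have non-scalar automorphisms. Hence $X(\cD)=Y_{g,k}$ and $\nu(\cD)=\dim Y_{g,k}$.
\end{proof}

\begin{corollary}
\label{weight}
A smooth Betti space or a generic multiplicative quiver variety of dimension $d$ belongs to $\cC_d$.
\end{corollary}
\begin{proof}
After inserting trivial cell letters on $V_0$, equation \eqref{relation} is a free system $\cD$ with variables $a_i$, $b_i$, $c_j$. Its circuits are the closed strands and one circuit labeled $0$, and its weight is $d+2\dim\cU$. By Remark \ref{tower}, the map $X(\cD)\too X$ is a tower of affine bundles of total rank $\dim\cU$.

For a quiver, attach to each arrow $i\to j$ two variables $x\in GL(V_i)$ and $x'\in GL(V_j)$, and the equation
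\[(x\oplus x')^{-1}\omega_1\omega_2\omega_3\omega_4=1,\]
where each $\omega_l$ exchanges the two summands. Let $c=n_in_j$. By \eqref{slice}, up to a factor $\Aff^{3c}$ this equation reads
\[x\oplus x'=E(e)F(a)E(a^*)F(f)E(e').\]
Its solutions are parametrized by an arbitrary $e$ and a pair $(a,a^*)$ with $1+aa^*$ invertible, and they satisfy $x=(1+a^*a)^{-1}$ and $x'=1+aa^*$. Adding the relation at each vertex gives a free system, whose quotient is a vector bundle of rank $4\sum c$ over the quiver variety. Its weight is $2+10\sum c-2\sum n_i^2$, which equals $d+8\sum c$ by \eqref{quiverdim}.
\end{proof}

\section{The terminal pieces}
\label{third}
This section is devoted to the following statement.

\begin{proposition}
\label{closed}
The variety $Y=Y_{g,k}$ is unirational, and $\DD Y$ is homotopy equivalent to a sphere of dimension $\dim Y-1$.
\end{proposition}

By Example \ref{closedex} we may assume that $g,k\geq2$. In Section \ref{3.1} we reduce the problem to the study of a volume form. In Sections \ref{3.2} and \ref{3.3} we use Whittaker reduction to identify this form, on a Galois cover, with the invariant form of a torus. The action of the Galois group is computed in Section \ref{3.4}.

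\subsection{Recollections on skeleta}
\label{3.1}
Let $\theta$ be a nonzero rational top form on an irreducible variety with function field $K$. For a quasi-monomial valuation $v$ of $K/\CC$ and a smooth projective model $\overline Y$ of $K$, put
\[A_\theta(v)\coloneqq A_{\overline Y}(v)+v(\dv\theta),\]
where $A_{\overline Y}$ is the log discrepancy \cite{jm}. This does not depend on the model. The form $\theta$ is \emph{logarithmic} if $A_\theta\geq0$. Its \emph{skeleton} $\Sk(\theta)$ is then the zero set of $A_\theta$, with the topology of pointwise convergence. The \emph{link} of the skeleton is the space of its nontrivial valuations modulo scaling. We use two standard facts, for which we refer to \cite{mms} and \cite[Proposition 5.20]{km}.
\begin{enumerate}[label=(S\arabic*),topsep=2.5pt,itemsep=2.5pt]
\item If $(\overline Y,D)$ is a projective dlt pair and $\dv\theta=-D$, then $\theta$ is logarithmic and $\Sk(\theta)$ is the cone over the dual complex of $D$. In particular, the skeleton of the invariant form on a torus is the real vector space of monomial valuations.
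\item If $K'/K$ is a finite Galois extension, restriction of valuations preserves $A_\theta$. Hence $\theta$ is logarithmic on $K$ if it is so on $K'$. In this case restriction is a continuous surjection of skeleta whose fibers are the Galois orbits.
\end{enumerate}

\begin{lemma}
\label{mmp}
Let $\theta$ be a logarithmic and nowhere vanishing top form on a smooth connected affine variety $Y$. Suppose that every $f\in\CC[Y]$ with $v(f)\geq0$ for all $v\in\Sk(\theta)$ is constant. Then the link of $\Sk(\theta)$ is a finite cell complex homotopy equivalent to $\DD Y$.
\end{lemma}
\begin{proof}
Since $Y$ is affine, it has a simple normal crossing compactification $(\overline Y,D)$ in which $D$ is the support of an effective ample divisor $A$. The divisor $F=\dv\theta+D$ is effective, supported on $D$, and linearly equivalent to $K_{\overline Y}+D$. If $v\in\Sk(\theta)$, then
\[0=\big(A_{\overline Y}(v)-v(D)\big)+v(F)\]
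with both terms nonnegative, so $v(F)=0$. The hypothesis now gives $H^0(\overline Y,mF)=\CC$ for all $m\geq0$.

For a small rational $\epsilon>0$ and a general $A'\sim_{\mathbb{Q}}A$, the boundary $D-\epsilon A+\epsilon A'$ is big and klt. By \cite[Corollaries 1.4.2 and 3.9.2]{bchm}, the $(K_{\overline Y}+D)$-minimal model program with scaling of $A$ terminates in a dlt pair $(\overline Y',D')$ on which the transform of $F$ is semiample. Its multiples have only constant sections, so this transform vanishes and $\dv\theta=-D'$.

The transform of $A$ is positive on each contracted ray, and therefore so is some component of the boundary. Under this condition a divisorial contraction or a flip induces a collapse of the dual complex \cite[Theorem 19]{dfkx}. So $\DD Y$ collapses to the dual complex of $D'$, and (S1) completes the proof.
\end{proof}

\subsection{Reduction along the longest element}
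\label{3.2}
Let $G=GL_k$. Write $T$ for the diagonal torus, $T'=T\cap SL_k$, $U$ and $\oU$ for the upper and lower unitriangular groups, $B=TU$, and $W=S_k$. Let $\alpha_i$ be the simple roots and $2\rho$ the sum of the positive roots. Symbols such as $du$ and $dt$ denote invariant top forms on groups, and $\doteq$ denotes equality up to a nonzero constant.

Let $\sigma_i(c)$ be the identity matrix with the block $\left(\begin{smallmatrix}c&-1\\1&0\end{smallmatrix}\right)$ inserted in rows and columns $i$ and $i+1$. Fix a reduced word $(i_1,\ldots,i_N)$ for the longest element, and represent this element by $w_0=\sigma_{i_1}(0)\cdots\sigma_{i_N}(0)$. We use the slice of $w_0$ with its reductive factor enlarged to $T$, namely
\[\Sigma=w_0TU\qquad\text{and}\qquad\Omega=Uw_0TU.\]
Conjugation $U\times\Sigma\too\Omega$ is an isomorphism, so $\mu^{-1}(\Sigma)\cong\mu^{-1}(\Omega)/U$ for any equivariant map $\mu$ to $G$. For $f=uw_0tu'\in\Omega$ define
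\[\tau(f)=t\qquad\text{and}\qquad\Delta(f)=\prod_{i<k}(t_1\cdots t_i).\]
Then $\Delta(f)\Delta(f^{-1})\doteq t^{2\rho}$, and the Haar form of $G$ is
\begin{equation}
\label{haar}
df\doteq t^{2\rho}\,du\,dt\,du'.
\end{equation}
The same formula holds for $SL_k$, where $t\in T'$ and $t^{2\rho}=\Delta(f)^2$.

Write $v_l=\sigma_{i_1}(c_1)\cdots\sigma_{i_l}(c_l)$. By \eqref{slice}, the map $c\mapsto v_N$ is an isomorphism $\Aff^N\too Uw_0$. Given $f,f'\in\Omega$, let $c$ be the point with $v_NB=f'B$. We call the pair $(f,f')$ \emph{good} if $fv_l\in\Omega$ for all $l$, and in this case we put
\[\xi_l(f,f')\coloneqq\Delta(fv_l)/\Delta(fv_{l-1}).\]

\begin{lemma}
\label{triangle}
The set of good pairs is stable under the action $(f,f')\mapsto(b_0fb_1^{-1},b_1f'b_2^{-1})$ of $B^3$, and the $\xi_l$ are eigenfunctions for this action. For fixed $f$, they identify the set of $u\in U$ such that $(f,uw_0)$ is good with $\Gm^N$, and $du\doteq d\xi_1\wedge\cdots\wedge d\xi_N$ with a constant independent of $f$. Moreover, a good pair satisfies
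\[\tau(ff')=\tau(f)\tau(f')\prod_l\alpha_{i_l}^\vee(\xi_l)\qquad\text{and}\qquad\Delta(ff')=\Delta(f)\Delta(f')\prod_l\xi_l.\]
\end{lemma}
\begin{proof}
The flags $v_lB$ form the unique gallery of the given type from $B$ to $f'B$. Replacing $f'$ by $b_1f'b_2^{-1}$ therefore replaces $v_l$ by an element of $b_1v_lt_lU$, where $t_l$ is a fixed permutation of the diagonal part of $b_1^{-1}$. This proves the first assertion.

Suppose that $fv_{l-1}=u''w_0tu'$, let $i=i_l$, and let $c'=c_l+u'_{i,i+1}$. Then $u'\sigma_i(c_l)\in\sigma_i(c')U$. If $c'=0$ it follows that $fv_l\notin\Omega$. Otherwise $\sigma_i(c')\in\oU\alpha_i^\vee(c')U$, so $fv_l\in\Omega$ and $\tau(fv_l)=t\alpha_i^\vee(c')$. Hence $\xi_l=c'$, which differs from $c_l$ by a regular function of $f$ and the previous coordinates. The remaining assertions follow.
\end{proof}

Now let $M=G^{2g-2}$ with its Haar form $dm$, and consider the moment map
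\[\mu:M\too SL_k,\qquad\mu(a_2,b_2,\ldots,a_g,b_g)=\zeta^{-1}\prod_{i\geq2}[a_i,b_i].\]
It is surjective, because every element of $SL_k$ is a commutator.

\begin{proposition}
\label{chart}
The Whittaker reduction $\mu^{-1}(\Sigma)$ contains an open torus $\TT_M$, on which $T$ acts by translations and $\tau\circ\mu$ is monomial. If $\theta_M$ is the invariant form of $\TT_M$, then on the open subset $U\times\TT_M$ of $M$ we have
\[dm\doteq\Delta(\mu)\,du\,\theta_M.\]
\end{proposition}
\begin{proof}
Write $\zeta\mu=f_1\cdots f_e$, where $e=4g-4$ and each $f_j$ is some $a_i^{\pm1}$ or $b_i^{\pm1}$. On the locus where all of these lie in $\Omega$, factor $f_j=u_jn_ju_j'$ with $n_j\in w_0T$. The vertices of the standard $e$-gon are all identified, so $u_1$ and the corners
\[u_j'u_{j+1},\qquad1\leq j<e,\]
form a system of coordinates on the $e$ unipotent factors of the $a_i$ and $b_i$. Conjugation by $U$ translates $u_1$ and fixes the corners.

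Let $M^\circ$ be the $B$-stable open set on which every pair $(f_1\cdots f_j,f_{j+1})$ is good. Applying Lemma \ref{triangle} to one corner at a time, we see that $M^\circ/U$ is a torus. Its coordinates are the $\tau(a_i)$, the $\tau(b_i)$, and the functions $\xi$ of these pairs. They are all eigenfunctions for $T$, the map $\tau\circ\mu$ is monomial in them, and
\[\Delta(\mu)\doteq\prod_j\Delta(f_j)\prod\xi.\]
Comparing with \eqref{haar} gives the formula for $dm$. Finally, $M^\circ/U\cong M^\circ\cap\mu^{-1}(\Sigma)$.
\end{proof}

Taking $f=w_0^{-1}$ in Lemma \ref{triangle}, we also obtain an open torus $\TT_-\subset\oU\cap\Omega$, on which $T/\Gm$ acts freely by translations. Its invariant form $\theta_-$ satisfies
\begin{equation}
\label{minus}
d\bar p\doteq\Delta(\bar p)\,\theta_-,\qquad\bar p\in\TT_-.
\end{equation}
Since every simple coroot occurs among the $\alpha_{i_l}^\vee$, the map $\tau:\TT_-\too T'$ is a translate of a split surjection. Therefore the fiber product
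\[\TT_1\coloneqq\left\{(m_0,\bar p)\in\TT_M\times\TT_-\mid\tau(\mu(m_0))=\tau(\bar p)\right\}\]
is again a torus.

\subsection{The last handle}
\label{3.3}
Writing $a=a_1$ and $b=b_1$, the equation of $Y$ becomes
\[\mu(m)=b\,(aba^{-1})^{-1}.\]
Divide $da\,db\,dm$ by the Haar form of $SL_k$ along this equation, and then by the Haar form of $PGL_k$ along the orbits. By Example \ref{closedex}, this gives a nowhere vanishing top form $\theta$ on $Y$.

Let $\widetilde Y$ be the variety of points of $Y$ at which $b$ has distinct eigenvalues, together with an ordering $t\in T$ of these eigenvalues. It is a $W$-torsor over an open subset of $Y$. We identify it with the space of solutions satisfying $b=t$, modulo $T/\Gm$. The torus $T$ acts on it by the \emph{twist} $a\mapsto as$, and the action map is $W$-equivariant.

\begin{proposition}
\label{torus}
There is a torus $\TT$ with the following properties.
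\begin{itemize}[topsep=2.5pt,itemsep=2.5pt]
\item $\TT$ is an extension of $\TT'=(\TT_1/T)\times T$ by $T$.
\item The locus in $\TT$ where the last coordinate $t$ of $\TT'$ has distinct entries is an open subset of $\widetilde Y$, on which the twist is translation by the kernel of $\TT\too\TT'$.
\item The pullback of $\theta$ to this open subset is an invariant form of $\TT$.
\end{itemize}
\end{proposition}
\begin{proof}
By the Weyl integration formula, restricting to $b=t$ replaces $db$ by $\prod_\alpha(1-\alpha(t))\,dt$, where $\alpha$ runs over all roots. Suppose that $a=u_1nu_2\in\Omega$, with $n=w_0s$. After conjugating by $u_1^{-1}$, the equation becomes
\begin{equation}
\label{gauss}
\mu(m)=p\,t\,\bar p\,w_0(t)^{-1},
\end{equation}
where
\[p=u_1^{-1}tu_1t^{-1}\in U\qquad\text{and}\qquad\bar p=n(u_2t^{-1}u_2^{-1}t)n^{-1}\in\oU.\]
For fixed $s$ and $t$, the map $(u_1,u_2)\mapsto(p,\bar p)$ is an isomorphism with Jacobian $\pm s^{2\rho}\prod_\alpha(1-\alpha(t))$. By \eqref{haar}, it follows that $\theta$ is obtained from
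\[ds\,dt\,dp\,d\bar p\,dm\]
by dividing along \eqref{gauss} and along the orbits of $T/\Gm$.

Restrict to $\bar p\in\TT_-$ and $m=u\cdot m_0$, with $u\in U$ and $m_0\in\TT_M$. Write
\[\mu(m_0)=w_0\,\tau(\mu(m_0))\,u_0\qquad\text{and}\qquad t\,\bar p\,w_0(t)^{-1}=v\,w_0\,\tau(\bar p)\,v'.\]
Comparing the three Bruhat components, \eqref{gauss} is equivalent to
\begin{equation}
\label{solve}
(m_0,\bar p)\in\TT_1,\qquad u=v'^{-1}u_0,\qquad p=v'^{-1}u_0v^{-1}.
\end{equation}
So these solutions are parametrized by $((m_0,\bar p),t,s)\in\TT_1\times T\times T$.

The two factors $\Delta$ in Proposition \ref{chart} and \eqref{minus} cancel against the factor $\Delta^2$ in the Haar form of $SL_k$. The unipotent components of the equation eliminate $du$ and $dp$ with Jacobian $\pm1$, and the torus component turns $\theta_M\theta_-$ into the invariant form of $\TT_1$. We are left with the invariant form of $\TT_1\times T\times T$.

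The group $T/\Gm$ acts freely on this torus by translations, and we let $\TT$ be the quotient. The twist fixes $m$, $p$, $\bar p$, and $t$, and translates $s$.
\end{proof}

\subsection{The action of the Weyl group}
\label{3.4}
We first look at the divisors along which two eigenvalues of $b$ collide.

\begin{lemma}
\label{fixed}
The variety $\widetilde Y$ is irreducible. The group $W$ acts birationally on $\TT$ and $\TT'$, and the simple reflection $s_i$ fixes the general point of the divisor $\{\alpha_i(t)=1\}$ in $\TT'$.
\end{lemma}
\begin{proof}
Let $Q$ be the variety of tuples $(m,b,b',t)$, where $b$ and $b'$ are cyclic matrices with the same characteristic polynomial as $t\in T$, and $\mu(m)=bb'^{-1}$. The group $G$ acts on the first three entries and $W$ acts on the last. A cyclic matrix with ordered eigenvalues determines the complete flag formed by the kernels of $(b-t_1)\cdots(b-t_j)$. When the flags of $b$ and $b'$ are transverse, we can conjugate them into standard position, uniquely up to $T$. Then $b=pt$ and $b'^{-1}=\bar p\,w_0(t)^{-1}$, and we obtain a solution of \eqref{gauss}.

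The formulas \eqref{solve} make sense for every $t\in T$. They describe an irreducible open subset $Q^\circ\subset Q$, whose quotient by $G$ is the open subset of $\TT'$ on which $b$ and $b'$ are cyclic. The map $\mu:\TT_M\too\Sigma\cap SL_k$ is dominant, so by \eqref{solve} the map $(p,\bar p):\TT_1\too U\times\oU$ is dominant for each $t$. A general triangular matrix with given diagonal is cyclic. Therefore $Q^\circ/G$ meets the divisor $\{\alpha_i(t)=1\}$.

The points of $Q^\circ$ over this divisor are fixed by $s_i$. Hence $Q^\circ\cap s_iQ^\circ$ is a nonempty open set containing them, which proves the assertions about $\TT'$. The open subset of $\widetilde Y$ in Proposition \ref{torus} is the preimage of $Q^\circ/G$ under $b'=aba^{-1}$, so it too meets its translate by each $s_i$. Since $Y$ is connected, $W$ permutes the components of the smooth variety $\widetilde Y$ transitively. So there is only one component.
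\end{proof}

Let $\Lambda$ and $\Lambda'$ be the spaces of monomial valuations of $\TT$ and $\TT'$. The group $W$ preserves $\theta$. It preserves the invariant form $\theta'$ of $\TT'$ up to sign, since $\theta'$ is obtained by dividing $\theta$ along the twist. By (S1), $W$ acts on $\Lambda$ and $\Lambda'$ by homeomorphisms which commute with scaling and with the projection $\Lambda\too\Lambda'$.

\begin{lemma}
\label{wall}
The reflection $s_i$ fixes every $v\in\Lambda'$ such that $v(\alpha_i(t))=0$.
\end{lemma}
\begin{proof}
Complete $y=\alpha_i(t)$ to a basis $y,x_1,\ldots,x_l$ of characters of $\TT'$, and let $q=(y-1)/(y+1)$. Then $s_i^*q=-q$, so $s_i$ preserves the form
\[\frac{1-q^2}{2q}\,\theta'\doteq d\log q\wedge d\log x_1\wedge\cdots\wedge d\log x_l\]
up to sign. It therefore acts on the skeleton $\Lambda''\cong\RR^{l+1}$ of this form, which consists of the valuations that are monomial in $(q,x_1,\ldots,x_l)$.

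The order of vanishing along $\{q=0\}$ is a point of $\Lambda''$. By Lemma \ref{fixed}, at this point we have
\[v\big(s_i^*x_j/x_j-1\big)>0\qquad\text{for all }j.\]
These inequalities persist in a neighborhood, where they imply that $s_iv=v$. By Newman's theorem \cite{new}, a homeomorphism of finite order of a connected manifold which fixes a nonempty open set pointwise is the identity. So $s_i$ acts trivially on $\Lambda''$. Finally, the hyperplanes $\{v(q)=0\}\subset\Lambda''$ and $\{v(y)=0\}\subset\Lambda'$ coincide, because both consist of the monomial valuations in the $x_j$ over the trivially valued field $\CC(q)=\CC(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closed}]
By Proposition \ref{torus} and Lemma \ref{fixed}, the field $\CC(\TT)$ is a Galois extension of $\CC(Y)$ with group $W$. So $Y$ is unirational, and $\theta$ is logarithmic by (S2).

Suppose that $f\in\CC[Y]$ is nonnegative on $\Sk(\theta)$. Its pullback to $\TT$ is a Laurent polynomial in the coordinates other than $t$, with coefficients in $\CC(t)$. Using the valuations in $\Lambda$ which are trivial on $\CC(t)$, we see that it depends only on $t$. So $f$ is a rational function of the characteristic polynomial of $b$. The automorphism $(a,b)\mapsto(a,ba)$ of $Y$ preserves $\theta$, so $f$ is also a function of the characteristic polynomial of $ba$. Since $\mu$ is surjective, the pair $(a,b)$ takes all values in $G\times G$, and therefore $f$ is constant.

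By Lemma \ref{mmp}, $\DD Y$ is homotopy equivalent to the link of $\Sk(\theta)$. By (S2), the link of $\Lambda/W$ maps to it by a continuous bijection, which is a homeomorphism by compactness. It remains to compute $\Lambda/W$.

Choose linear coordinates $(\kappa,\lambda,\eta)\in\RR^e\times\RR^k\times\RR^k$ on $\Lambda$ such that $(\kappa,\lambda)$ are coordinates on $\Lambda'$, $\lambda_j=v(t_j)$, and the twist translates $\eta$. The group $W$ permutes the entries of $\lambda$. Translating a valuation by $\eta$ is induced by the action map of the twist, which is $W$-equivariant, so $w(v+\eta)=w(v)+w(\eta)$. Combining this with Lemma \ref{wall} and with $s_i^2=1$, we find that on the wall $\alpha_i(\lambda)=0$,
\[s_i(\kappa,\lambda,\eta)=\big(\kappa,\lambda,s_i\eta-\psi_i(\kappa,\lambda)\alpha_i^\vee\big)\]
for a continuous and positively homogeneous function $\psi_i$. Extend $\psi_i$ to $\Lambda'$ by projecting $\lambda$ orthogonally onto the wall, and replace $\eta$ by
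\[\eta'=\eta+\sum_i\psi_i(\kappa,\lambda)\,\omega_i^\vee,\]
where $\alpha_j(\omega_i^\vee)=\delta_{ij}$. Along its wall, $s_i$ now acts by $\eta'\mapsto s_i\eta'$.

Every $W$-orbit meets the closed set on which $\lambda$ is dominant, and the stabilizer of a dominant $\lambda$ is generated by the simple reflections that fix it. Therefore the map
\[(\kappa,\lambda,\eta')\longmapsto\Big(\kappa,\ \prod_j\big(z-\lambda_j-\sqrt{-1}\,\eta_j'\big)\Big)\]
on this closed set induces a continuous bijection from $\Lambda/W$ to $\RR^e\times\CC^k$, where $\CC^k$ is the space of monic polynomials in $z$ of degree $k$. It intertwines scaling with a linear action of $\RR_{>0}$ with positive weights. The link of $\Lambda/W$ is thus a sphere of dimension $e+2k-1=\dim Y-1$.
\end{proof}

\section{The boundary complex}
\label{fourth}
We now translate the decomposition of Section \ref{second} into motives and combine it with Proposition \ref{closed}.

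\begin{lemma}
\label{pieces}
Let $Z$ be a nonempty union of connected components of a variety in $\cC_\nu$. There are finitely many varieties $Y_s$ of the form $Y_{g,k}$, and integers $b_s$ with $\dim Y_s+2b_s=\nu$, such that
\begin{itemize}[topsep=2.5pt,itemsep=2.5pt]
\item $M^c(Z)$ is an iterated extension of the motives $M^c(Y_s)(b_s)[2b_s]$,
\item $\dim Z=\max_s(\dim Y_s+b_s)$, and
\item the indices $s$ attaining this maximum are in bijection with the irreducible components of $Z$ of maximal dimension, each of which is stably birational to the corresponding $Y_s$.
\end{itemize}
In particular, if $Z$ is irreducible of dimension $\nu$, then all the $b_s$ are nonnegative and exactly one of them is zero.
\end{lemma}
\begin{proof}
The three statements hold for the irreducible varieties $Y_{g,k}$. They are preserved by the two operations of Definition \ref{classes}, by (M1), (M2), and the invertibility of the Tate twist. Here we use that an affine bundle induces bijections on connected and on irreducible components, and is birationally trivial over each irreducible component. The last claim follows from $\dim Y_s+b_s=\nu-b_s$.
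\end{proof}

\begin{theorem}
\label{main}
Let $X$ be a connected component of a smooth Betti space or of a generic multiplicative quiver variety, and let $d=\dim X$. Then $X$ is unirational, and $\DD X$ is homotopy equivalent to $S^{d-1}$.
\end{theorem}
\begin{proof}
By Corollary \ref{weight}, Lemma \ref{pieces} applies to $X$ with $\nu=d$. Let $Y$ be the unique piece with $b_s=0$. It has dimension $d$, so $d$ is even. It is stably birational to $X$, so $X$ is unirational by Proposition \ref{closed}. By (M3), the functors $\Hom(-,\ZZ[p])$ vanish on all the other pieces. Hence
\[\widetilde H^*(\DD X,\ZZ)\cong\widetilde H^*(\DD Y,\ZZ)\cong\widetilde H^*(S^{d-1},\ZZ).\]

If $d=0$ there is nothing more to prove, and if $d=2$ then $\DD X$ is a graph with the cohomology of a circle. Suppose that $d\geq4$, and choose a simple normal crossing compactification $(\overline X,D)$ in which $D$ supports an ample divisor. The Lefschetz hyperplane theorem \cite[Theorem 7.4]{mil} gives $\pi_1(D)\cong\pi_1(\overline X)$, and this group is trivial because $\overline X$ is unirational \cite{ser}. The fundamental group of a normal crossing divisor surjects onto that of its dual complex. So $\DD X$ is a simply connected finite complex with the integral homology of $S^{d-1}$, and the theorems of Hurewicz and Whitehead complete the proof.
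\end{proof}

\begin{corollary}
Let $C_1,\ldots,C_r$ be generic semisimple conjugacy classes in $GL_n$, with arbitrary multiplicities. If the corresponding character variety of the $r$-punctured sphere is nonempty of dimension $d$, then its dual boundary complex is homotopy equivalent to $S^{d-1}$.
\end{corollary}
\begin{proof}
This variety is a smooth Betti space, and it is connected by \cite{hlrv2}.
\end{proof}

\end{document}
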